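\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}

\newcommand{\bb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ac}{\mathcal{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Almost Rapid Decay]{Nonpositively Curved Groups with Almost Rapid Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every CAT(0) group satisfies the Rapid Decay inequality with the $\ell^2$ norm replaced by the $\ell^p$ norm, for every $p<2$ and with a polynomial whose degree does not depend on $p$. For proper actions on nonpositively curved spaces of bounded geometry, cocompact or not, the growth of amenable subgroups is the only obstruction to these inequalities.
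\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be a discrete group with a length function $\ell$, and write $B(r)$ for the set of elements of length at most $r$. The \emph{property of Rapid Decay} (property RD) asks for a polynomial $P$ such that
$$\|f\|_*\leq P(r)\|f\|_2$$
whenever $f\in{\bb C}G$ is supported in $B(r)$. Here $\|f\|_*$ is the norm of $f$ in the reduced C*-algebra. U.~Haagerup discovered this inequality for free groups \cite{Haagerup}, P.~Jolissaint developed its theory \cite{Jolissaint}, and P.~de la Harpe proved it for hyperbolic groups \cite{Harpe}. It is the analytic input of the work of A.~Connes and H.~Moscovici on the Novikov conjecture \cite{CM} and of V.~Lafforgue on the Baum-Connes conjecture \cite{Laf2}. A.~Valette conjectured property RD for cocompact lattices in semisimple Lie groups \cite{Valette}. The same question arises for every \emph{CAT(0) group}, that is, every group with a proper and cocompact isometric action on a CAT(0) space.

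The published positive answers rely on a close knowledge of the triangles or of the flats of the space. They include buildings of type $\tilde A_2$ \cite{RRS} (see also \cite{BN}), symmetric spaces of type $A_2$ and their products with rank one spaces \cite{Laf1,Ch1}, and certain $2$-complexes \cite{BP}. Cube complexes and spaces with isolated flats were treated by I.~Chatterji and K.~Ruane in \cite{CR}, which is the starting point of the present paper. Surveys can be found in \cite{Ch2,Sapir}. We show that no such knowledge is needed if one gives up an arbitrarily small amount in the exponent.

\begin{thm}\label{main}
Let $G$ be a CAT(0) group with a word length. There is a polynomial $P$, and for each $1\leq p<2$ there is a constant $C_p$, such that
\begin{equation}\label{KS}
\|f\|_*\leq C_p\,P(r)\|f\|_p
\end{equation}
for every $f\in{\bb C}G$ supported in $B(r)$. More precisely, there is a constant $C$ such that
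\begin{equation}\label{ARD}
\|f\|_*\leq r^C\exp\Big(\frac{Ch}{\log h}\Big)\|f\|_2
\end{equation}
whenever $r\geq2$, $h\geq3$, and $f$ is supported on at most $e^h$ elements of $B(r)$.
\end{thm}

We refer to \eqref{ARD} as \emph{almost Rapid Decay}. It is property RD up to a factor $|\supp f|^{o(1)}$. The range $1\leq p<2$ is that of the Kunze-Stein phenomenon for semisimple Lie groups \cite{Cowling}. It is optimal apart from its endpoint, since \eqref{KS} with $p>2$ forces polynomial growth. The endpoint $p=2$ is property RD itself, and we do \emph{not} prove it.

The action need not be cocompact, and the CAT(0) inequality can be replaced by the convexity of distance functions (Definition \ref{convex}). This allows Busemann spaces and injective spaces, so that Theorem \ref{main} holds for their cocompact groups as well. Without cocompactness there is an obstruction, found by Jolissaint: an amenable subgroup may meet the balls in too many points. This is what separates non-cocompact lattices of higher rank from those of rank one in \cite{CR}. For almost Rapid Decay it turns out to be the only obstruction.

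\begin{thm}\label{charact}
Let $G$ be a finitely generated group with a word length, acting properly by isometries on a convex metric space of bounded geometry, for instance a Hadamard manifold with curvature bounded below. The following are equivalent.
\begin{itemize}
\item[(a)] The group $G$ has almost Rapid Decay.
\item[(b)] Inequality \eqref{KS} holds for all $1\leq p<2$, with a single polynomial $P$.
\item[(c)] Inequality \eqref{KS} holds for some $p>1$.
\item[(d)] One polynomial in $r$ bounds $|H\cap B(r)|$ for all amenable subgroups $H$.
\item[(e)] One polynomial in $r$ bounds $|H\cap B(r)|$ for all virtually nilpotent subgroups $H$.
\end{itemize}
\end{thm}

The next statements use both the full range of exponents and the polynomial dependence on $r$. For groups with property RD, part (a) holds with $\eps=0$ by M.~Sapir \cite{Sapir}, and part (b) is due to B.~Anderson-Sackaney, T.~de Laat, E.~Samei and M.~Wiersma \cite{ALSW}.

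\begin{cor}\label{growth}
Let $G$ be a CAT(0) group, or any group satisfying the conditions of Theorem \ref{charact}.
\begin{itemize}
\item[(a)] There is $s$ with the following property. For every $\eps>0$ there is $c>0$ such that $|AA'|\geq c\,r^{-s}|A|^{1-\eps}|A'|$ for all $r\geq2$ and all nonempty finite sets $A\subseteq B(r)$ and $A'\subseteq G$.
\item[(b)] Let $\mu$ be a probability measure on $G$ with finite entropy and finite logarithmic moment, whose support generates $G$ as a semigroup. If the Koopman representation of a $\mu$-stationary space is weakly contained in the regular representation, then its Furstenberg entropy equals the asymptotic entropy of $\mu$.
\end{itemize}
\end{cor}

Almost Rapid Decay can also take the place of property RD in Lafforgue's work. We refer to \cite{GJV} for an account of the cases obtained from property RD.

\begin{cor}\label{bc}
The Baum-Connes conjecture (without coefficients) holds for the following groups.
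\begin{itemize}
\item[(a)] Finitely generated groups which satisfy condition (e) above and act properly by isometries on a Hadamard manifold whose curvature tensor and its covariant derivative are bounded.
\item[(b)] Subgroups of CAT(0) groups.
\end{itemize}
\end{cor}

The criterion for property RD used in \cite{CR}, which goes back to \cite{Laf1}, requires in every triangle a point that each side determines up to polynomially many choices. We ask for much less. For a Markov chain with spectral gap of order $k^{-2}$, we want a point that a path of length $O(k)$ determines in this sense, with a probability that is not too small. Such a path may be far too short for the chain to mix. It can however be steered through any bounded number of large sets, and convexity shows that this suffices.

Section \ref{basics} contains the criterion (Proposition \ref{crit}) and involves no geometry. Section \ref{geom} deals with convex metric spaces and involves no Markov chains. The two are combined in Section \ref{steer}, where Theorems \ref{main} and \ref{charact} are proved. The corollaries are deduced in Section \ref{appl}.

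\section{Almost Rapid Decay and a criterion}\label{basics}
In this section $G$ is any discrete group and $\ell$ is a length function on it. Thus $\ell:G\to{\bb R}_+$ vanishes at the identity $e$, is invariant under inversion, and is subadditive. The norm $\|f\|_*$ is that of left convolution by $f$ on $\ell^2(G)$. We will use freely that $\|f\|_2\leq\|f\|_*$, and that $\|f\|_*\leq\|f'\|_*$ when $|f|\leq f'$ pointwise.

\begin{defi}
The group $G$ has \emph{almost Rapid Decay} with respect to $\ell$ if there is a constant $C$ such that \eqref{ARD} holds for all $r\geq2$, all $h\geq3$, and all $f$ supported on at most $e^h$ elements of $B(r)$.
\end{defi}

This property passes to subgroups with the induced length, because the norm $\|f\|_*$ of a function supported on a subgroup can be computed in that subgroup.

\begin{prop}\label{easy}
\begin{itemize}
\item[(1)] If $G$ has almost Rapid Decay, then \eqref{KS} holds for all $1\leq p<2$ with a single polynomial $P$. Moreover there is $s$, independent of $p$, such that $\|f\|_*\leq C'_p\|(1+\ell)^sf\|_p$ for all $f\in{\bb C}G$.
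\item[(2)] If \eqref{KS} holds for some $p>1$, then one polynomial bounds $|H\cap B(r)|$ for all amenable subgroups $H$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $f$ be supported in $B(r)$, with $r\geq2$. List its support as $g_1,g_2,\dots$ in order of decreasing $|f|$, so that $|f(g_i)|\leq i^{-1/p}\|f\|_p$. The restriction of $f$ to the $g_i$ with $2^j\leq i<2^{j+1}$ has $\ell^2$ norm at most $2^{-j(1/p-1/2)}\|f\|_p$, and \eqref{ARD} applies to it with $h=j+3$. Hence
$$\|f\|_*\leq r^C\|f\|_p\sum_{j\geq0}2^{-j(1/p-1/2)}\exp\Big(\frac{C(j+3)}{\log(j+3)}\Big),$$
and the series converges for $p<2$. The weighted inequality, with $s=C+1$, follows by splitting $f$ over the sets $\{2^j\leq1+\ell<2^{j+1}\}$.

(2) A nonnegative function supported on an amenable subgroup satisfies $\|f\|_*=\|f\|_1$. For the characteristic function of a finite set $A\subseteq H\cap B(r)$ this gives $|A|^{1-1/p}\leq C_pP(r)$.
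\end{proof}

\begin{defi}
A \emph{reversible chain} on a finite set $A$ consists of a stochastic matrix $\kappa$ and a probability measure $\pi$ of full support, with $\pi(x)\kappa(x,y)=\pi(y)\kappa(y,x)$. It has \emph{gap at least $\gamma$} if every $\varphi:A\to{\bb R}$ satisfies
$$\gamma\Var_\pi(\varphi)\leq\frac12\sum_{x,y}\pi(x)\kappa(x,y)\big(\varphi(x)-\varphi(y)\big)^2.$$
A \emph{path of length $n$} is a sequence $\omega=(y_0,\dots,y_n)$. The law of the stationary path of length $n$ is
$${\bb P}_n(\omega)=\pi(y_0)\kappa(y_0,y_1)\cdots\kappa(y_{n-1},y_n).$$
\end{defi}

The group $G$ acts on paths in $G$ by left translation. The following proposition is the tool by which almost Rapid Decay will be obtained.

\begin{prop}\label{crit}
Suppose that there is an integer $b\geq2$ with the following property. For every integer $k\geq2$, every $R\geq2$, and every reversible chain with gap at least $b/k^2$ on a finite set $A\subseteq B(R)$, there is a set $E$ of paths of length $bk$ in $A$ such that
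\begin{itemize}
\item[(i)] ${\bb P}_{bk}(E)\geq k^{-bk}$,
\item[(ii)] each $G$-orbit contains at most $(kR)^b$ elements of $E$.
\end{itemize}
Then $G$ has almost Rapid Decay.
\end{prop}

We first fix some notation. Replacing $f(g)$ by $|f(g)|+|f(g^{-1})|$ does not decrease $\|f\|_*$, and at most doubles $\|f\|_2$ and the size of the support. So it is enough to prove \eqref{ARD} when $f$ is nonnegative and symmetric, $\|f\|_*=1$, and the set $S=\supp f\cup\{e\}\subseteq B(r)$ has at most $e^h$ elements. At the cost of a larger constant we also assume $h\geq b^4$.

The symmetric matrix $T(x,y)=f(x^{-1}y)$ acts on $\ell^2(G)$ with norm $1$, since inversion conjugates it to left convolution by $f$. Put
$$u_n=-\log\|T^n\delta_e\|_2=-\log\|f^{*n}\|_2.$$
Our aim is to bound $u_1$. We have $u_0=0$, and $(u_n)$ is nondecreasing. It is concave, by the Cauchy-Schwarz inequality applied to $\|T^n\delta_e\|_2^2=\langle T^{n-1}\delta_e,T^{n+1}\delta_e\rangle$. Finally $u_n/n\to0$, because the canonical trace is faithful on the reduced C*-algebra.

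For a nonempty finite set $A\subseteq G$, let $\lambda(A)$ be the largest eigenvalue of the restriction $T_A$ of $T$ to $A\times A$. It is also the norm of $T_A$. The next lemma is a spectral form of the classical extraction of an expanding subgraph by an extremal choice, see for instance \cite{KSz}.

\begin{lemma}\label{extract}
Let $N\geq1$ and $0<t\leq1$. There are a set $A\subseteq S^N$ and a positive unit vector $\xi\in\ell^2(A)$ such that
$$-\log\lambda(A)\leq u_N-u_{N-1}+tNh,$$
and such that
$$\pi(x)=\xi(x)^2,\qquad\kappa(x,y)=\frac{T(x,y)\xi(y)}{\lambda(A)\xi(x)}$$
define a reversible chain on $A$ with gap at least $t/2$.
\end{lemma}

\begin{proof}
The vectors $T^{N-1}\delta_e$ and $T^N\delta_e$ are supported in $S^N$, so $\lambda(S^N)\geq e^{-(u_N-u_{N-1})}$. Choose a nonempty $A\subseteq S^N$ which maximizes $\lambda(A)|A|^{-t}$. Then $\lambda(A)\geq\lambda(S^N)|S^N|^{-t}$, which is the first assertion. By maximality $\lambda(A')<\lambda(A)$ for every proper subset $A'$, so $T_A$ is irreducible. Let $\xi$ be its Perron-Frobenius unit eigenvector. Then $(\kappa,\pi)$ is a reversible chain, and $\kappa$ is conjugate to $T_A/\lambda(A)$.

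If $|A|=1$ there is nothing more to prove. Otherwise let $\lambda'$ be the second largest eigenvalue of $T_A$, with real eigenvector $\psi$. As $\psi$ is orthogonal to $\xi$, it takes both signs. Changing its sign if necessary, we may assume that $A'=\{\psi>0\}$ has at most $|A|/2$ elements. The positive part $\psi^+$ satisfies $T_A\psi^+\geq T_A\psi=\lambda'\psi$ pointwise, so that $\langle T_A\psi^+,\psi^+\rangle\geq\lambda'\|\psi^+\|_2^2$. Therefore $\lambda'\leq\lambda(A')\leq2^{-t}\lambda(A)$, and the gap is at least $1-2^{-t}\geq t/2$.
\end{proof}

\begin{lemma}\label{key}
Under the hypothesis of Proposition \ref{crit}, all integers $k\geq b$, $n\geq bk$ and $N\geq1$ satisfy
\begin{equation}\label{star}
u_n\leq n(u_N-u_{N-1})+2b\Big(\frac{nNh}{k^2}+k\log k+\log(Nr)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{extract} with $t=2b/k^2\leq1$ gives a chain on $A\subseteq B(Nr)$ with gap at least $b/k^2$. Take the set $E$ provided by the hypothesis, and let $E'$ consist of the paths of length $n$ in $A$ which begin with a path of $E$. Then ${\bb P}_n(E')\geq k^{-bk}$, and each $G$-orbit contains at most $(kNr)^b$ elements of $E'$.

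For $\omega=(y_0,\dots,y_n)$ put $w(\omega)=\prod_iT(y_{i-1},y_i)$. This weight is invariant under translation. Let $Q(x,y)$ be the total weight of the paths of $E'$ from $x$ to $y$. Since ${\bb P}_n(\omega)=\lambda(A)^{-n}\xi(y_0)w(\omega)\xi(y_n)$, we have
$$k^{-bk}\lambda(A)^n\leq\langle Q\xi,\xi\rangle\leq\|Q\|_{HS},$$
where $\|Q\|_{HS}^2=\sum_{x,y}Q(x,y)^2$. On the other hand $Q(x,y)\leq f^{*n}(x^{-1}y)$, and every orbit contains exactly one path starting at $e$. Hence
\begin{align*}
\|Q\|_{HS}^2&\leq\sum_{\omega\in E'}w(\omega)f^{*n}(y_0^{-1}y_n)\\
&\leq(kNr)^b\sum_{\omega\in G^{n+1},\ y_0=e}w(\omega)f^{*n}(y_n)=(kNr)^b\|f^{*n}\|_2^2.
\end{align*}
Taking logarithms gives $u_n\leq-n\log\lambda(A)+bk\log k+\frac b2\log(kNr)$. The bound on $\lambda(A)$ now yields \eqref{star}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
All constants below depend only on $b$. Let $n_0$ be the power of two with $\sqrt h\leq n_0<2\sqrt h$. We first show that
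\begin{equation}\label{apriori}
u_{n_0}\leq C_1(h+\log r).
\end{equation}
For $n\geq n_0$, apply \eqref{star} with $N=2n$ and
$$k=\big\lfloor b^{-1}\min(n,\,n^{2/3}h^{1/3})\big\rfloor.$$
The minimum is at least $\sqrt h\geq b^2$, so $k\geq b$, and clearly $n\geq bk$. By concavity $u_{2n}-u_{2n-1}\leq u_{2n}/(2n)$. After division by $n$ we obtain
$$\frac{u_n}{n}-\frac{u_{2n}}{2n}\leq\frac{C\log r}{n}+
\begin{cases}C(h/n+\log h)&\text{if }n\leq h,\\ C(h/n)^{1/3}\log n&\text{if }n>h.\end{cases}$$
We sum this over $n=n_0,2n_0,4n_0,\dots$ and use $u_n/n\to0$. The result is
$$\frac{u_{n_0}}{n_0}\leq C'\Big(\frac{h+\log r}{n_0}+(\log h)^2\Big),$$
which proves \eqref{apriori}.

\smallskip

Next we show that a large value of $u_1$ would make the sequence grow too fast for \eqref{apriori}. Put $K=\max(8b^2,bC_1)$. Choose $C_2\geq C_1$ so large that the number $\eta=C_2(h^{2/3}+\log r)$ satisfies
\begin{equation}\label{error}
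2b\big(k\log k+\log(2Nr)\big)\leq\eta
\end{equation}
whenever $1\leq k\leq2K\sqrt h\log h$ and $1\leq N\leq\sqrt h$. Let $v_n=u_n-\eta$. We claim that
\begin{equation}\label{claim}
v_1\leq10\,bK\,\frac{h}{\log h}.
\end{equation}
We may assume $v_1\geq h/\log h$. By monotonicity and \eqref{apriori},
$$h/\log h\leq v_N\leq C_1h\qquad(1\leq N\leq n_0).$$
For $1\leq N\leq n_0/2$ take $k=\lceil KNh/v_N\rceil$ and $n=bk$. Then
$$bN\leq k\leq2KNh/v_N\leq2K\sqrt h\log h.$$
We apply \eqref{star} with $2N$ in place of $N$. Concavity gives $u_{2N}-u_{2N-1}\leq(v_{2N}-v_N)/N$, and $u_N\leq u_n$ because $N\leq n$. Using \eqref{error} we get
$$v_N\leq\frac{bk}{N}(v_{2N}-v_N)+\frac{4b^2Nh}{k}\leq\frac{2bKh}{v_N}(v_{2N}-v_N)+\frac{v_N}{2}.$$
Thus $v_{2N}\geq v_N+v_N^2/(4bKh)$, and so
$$\frac1{v_N}-\frac1{v_{2N}}\geq\frac1{4bKh+v_N}\geq\frac1{5bKh}.$$
Summing over $N=1,2,4,\dots,n_0/2$, which gives at least $\frac12\log h$ terms, we obtain \eqref{claim}. Consequently $u_1\leq C(h/\log h+\log r)$. Since $e^{u_1}=\|f\|_*/\|f\|_2$, this is \eqref{ARD}.
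\end{proof}

\section{Convex metric spaces}\label{geom}
We use the notion of convexity introduced by W.~Takahashi \cite{Takahashi}, to which we add continuity. All balls are closed.

\begin{defi}\label{convex}
A \emph{convex metric space} is a metric space $(X,d)$ with a continuous map $X\times X\times[0,1]\to X$, written $(x,y,t)\mapsto[x,y]_t$, such that
\begin{equation}\label{conv}
d(w,[x,y]_t)\leq(1-t)\,d(w,x)+t\,d(w,y)
\end{equation}
for all $w,x,y\in X$ and $t\in[0,1]$. It has \emph{bounded geometry} if for all $R,\eps>0$ there is an integer $\Nc(R,\eps)$ such that every ball of radius $R$ is a union of at most $\Nc(R,\eps)$ sets of diameter at most $\eps$.
\end{defi}

Taking $w=x$ and $w=y$ in \eqref{conv} shows that $[x,y]_t$ is at distance $t\,d(x,y)$ from $x$ and at distance $(1-t)d(x,y)$ from $y$.

\begin{ex}
CAT(0) spaces and Busemann spaces are convex, with $t\mapsto[x,y]_t$ the geodesic from $x$ to $y$ (see \cite{BH}). So is every space with a conical geodesic bicombing, and in particular every injective metric space (see \cite{DL}). A proper metric space with a cocompact group of isometries has bounded geometry. By volume comparison, so does a Hadamard manifold with curvature bounded below.
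\end{ex}

The following sets play the part of the sets $C(x,y)$ of \cite{CR}. Their construction works in any metric space.

\begin{lemma}\label{hull}
Let $G$ act by isometries on a metric space $X$, let $x_0\in X$, and let $q\geq1$. To each nonempty finite set $Y\subseteq G$ one can attach finite sets $Yx_0=H_0(Y)\subseteq H_1(Y)\subseteq\dots\subseteq X$ with the following properties.
\begin{itemize}
\item[(i)] $H_j(gY)=gH_j(Y)$ for $g\in G$, and $H_j(Y)\subseteq H_j(Y')$ for $Y\subseteq Y'$.
\item[(ii)] $|H_j(Y)|$ is bounded by a polynomial in $|Y|+\diam(Yx_0)$ which depends only on $j$ and $q$.
\item[(iii)] For every $o\in X$ and all $z_1,\dots,z_q\in H_j(Y)$ there is $z\in H_{j+1}(Y)$ such that $d(z,z_a)\leq d(o,z_a)+1$ for $a=1,\dots,q$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a pair $({\bf z},{\bf R})$, with ${\bf z}\in X^q$ and ${\bf R}$ a $q$-tuple of nonnegative integers, \emph{admissible} if the balls $B(z_a,R_a)$ have a common point. For each admissible pair choose such a point $c({\bf z},{\bf R})$, in an arbitrary way. Suppose that $H_j(Y)$ is defined and has diameter $\Delta_j$. We obtain $H_{j+1}(Y)$ by adding to it the points
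$$y\,c(y^{-1}{\bf z},{\bf R}),$$
where $y\in Y$ and $({\bf z},{\bf R})$ is admissible, with ${\bf z}\in H_j(Y)^q$ and all $R_a\leq2\Delta_j+1$. Each new point lies in $\bigcap_aB(z_a,R_a)$. Property (i) follows by induction. So does (ii), because
$$\Delta_{j+1}\leq5\Delta_j+2,\qquad|H_{j+1}(Y)|\leq|H_j(Y)|+|Y|\,|H_j(Y)|^q(2\Delta_j+2)^q.$$
For (iii), take $z=z_1$ if $d(o,z_a)\geq\Delta_j$ for all $a$. Otherwise $d(o,z_a)\leq2\Delta_j$ for all $a$. The balls with radii $R_a=\lceil d(o,z_a)\rceil$ then all contain $o$, and a corresponding point of $H_{j+1}(Y)$ has the required property.
\end{proof}

The next proposition is where convexity is used. It says that a family of measures which is stable under the operation in (iii), for a bounded number of rounds, must contain a measure charging a ball of bounded radius. The idea of choosing a base point at which measures are balanced goes back to J.~Hersch \cite{Hersch}. Here the measures depend in turn on the base point.

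\begin{prop}\label{trap}
Let $X$ be a convex metric space of bounded geometry. There are integers $D,q\geq1$ and a number $0<\eps<1/4$ with the following property. Let $F\subseteq X$ be finite, and let $\Cc_0\subseteq\dots\subseteq\Cc_D$ be nonempty compact convex sets of probability measures on $F$. Call a set $V\subseteq F$ \emph{$j$-large} if $\nu(V)\geq\eps/q$ for some $\nu\in\Cc_j$. Assume the following.
\begin{itemize}
\item[$(*)$] Let $1\leq j\leq D$ and $o\in X$, and let $V_1,\dots,V_q$ be $(j-1)$-large. Then some measure in $\Cc_j$ gives mass at least $1-\eps$ to the set of those $z\in F$ for which every $V_a$ contains a point $z_a$ with $d(z,z_a)\leq d(o,z_a)+1$.
\end{itemize}
Then some measure in $\Cc_D$ gives mass at least $\eps$ to a ball of radius $1/\eps$.
\end{prop}

\begin{proof}
Put
$$D=\Nc(1,1/2),\qquad\theta=\frac1{16D},\qquad\eps=\theta^{D+2}.$$
Choose $q$ so that, for every $o\in X$, the $1$-Lipschitz functions $B(o,1)\to[-1,1]$ can be divided into at most $q$ classes of diameter at most $\eps$ in the supremum norm. This is possible by bounded geometry: one records the values, to within $\eps/3$, on an $\eps/3$-dense set of at most $\Nc(1,\eps/3)$ points. We argue by contradiction and assume that every measure in $\Cc_D$ gives mass less than $\eps$ to every ball of radius $1/\eps$.

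\smallskip

We begin by choosing a base point that depends continuously on a tuple $\nu=(\nu_0,\dots,\nu_D)$ in $\Cc=\Cc_0\times\dots\times\Cc_D$. Define
$$\Phi_\nu(x)=\sum_{j=0}^D\theta^j\int d(x,w)\,d\nu_j(w).$$
Since the $\nu_j$ are probability measures, $|\Phi_\nu(x)-\Phi_{\nu'}(x)|\leq\diam(F)\sum_j\|\nu_j-\nu'_j\|_1$ for every $x$. So the sets $O_x=\{\nu:\Phi_\nu(x)<\inf\Phi_\nu+\eps\}$ form an open cover of $\Cc$. Take a finite subcover $O_{x_1},\dots,O_{x_m}$ and a partition of unity $(t_1,\dots,t_m)$ subordinate to it. There is a continuous map $c_m$ from the simplex of probability vectors $(t_1,\dots,t_m)$ to $X$ such that
$$d(w,c_m(t_1,\dots,t_m))\leq\sum_it_i\,d(w,x_i)\qquad(w\in X).$$
Indeed, let $c_1=x_1$ and $c_i((1-t){\bf t},t)=[c_{i-1}({\bf t}),x_i]_t$. This is well defined and continuous because $[x,x_i]_1=x_i$ for all $x$, and the inequality follows from \eqref{conv}. The point $o(\nu)=c_m(t_1(\nu),\dots,t_m(\nu))$ depends continuously on $\nu$, and
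\begin{equation}\label{balance}
\Phi_\nu(o(\nu))<\inf\Phi_\nu+\eps.
\end{equation}

\smallskip

We now choose $\nu$. Writing $o=o(\nu)$, put
$$p(z)=[o,z]_{1/\max(1,d(o,z))}\in B(o,1),\qquad\beta_w(x)=d(x,w)-d(o,w).$$
Thus $p(z)$ is a unit step from $o$ towards $z$. The function $\beta_w$ is $1$-Lipschitz and maps $B(o,1)$ to $[-1,1]$, and $\beta_w(p(w))=-1$ if $d(o,w)\geq1$. For $0\leq j\leq D$ let
$$U_j(x)=\sum_{i<j}\int\beta_w(x)^+\,d\nu_i(w),\qquad L_j(\sigma;\nu)=\int U_j(p(z))\,d\sigma(z).$$
The function $L_j$ is continuous on $\Cc_j\times\Cc$ and affine in $\sigma$. Associate to $\nu$ the product over $j$ of the sets of minimizers of $L_j(\,\cdot\,;\nu)$ on $\Cc_j$. This correspondence has a closed graph and nonempty convex values. By Kakutani's fixed point theorem \cite{Kakutani} there is $\nu\in\Cc$ such that each $\nu_j$ minimizes $L_j(\,\cdot\,;\nu)$ on $\Cc_j$. We fix this $\nu$ and the point $o=o(\nu)$.

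\smallskip

We claim that
\begin{equation}\label{small}
L_j(\nu_j;\nu)\leq5D\eps\qquad(0\leq j\leq D).
\end{equation}
This is clear for $j=0$, as $U_0=0$. Let $j\geq1$. Divide $F$ into at most $q$ classes so that $|\beta_w-\beta_{w'}|\leq\eps$ on $B(o,1)$ whenever $w$ and $w'$ are in the same class. At least one class is $(j-1)$-large. List those which are as $V_1,\dots,V_q$, with repetitions if needed. For each $i<j$, the remaining classes have total $\nu_i$-mass at most $\eps$.

Let $\sigma\in\Cc_j$ be given by $(*)$. Outside a set of $\sigma$-mass at most $2\eps$, a point $z$ satisfies $d(o,z)>1/\eps$ and admits points $z_a\in V_a$ as in $(*)$. For such a point, \eqref{conv} gives
$$\beta_{z_a}(p(z))\leq\frac{d(z,z_a)-d(o,z_a)}{d(o,z)}\leq\eps.$$
Hence $\beta_w(p(z))\leq2\eps$ for all $w\in V_1\cup\dots\cup V_q$, and $U_j(p(z))\leq3D\eps$. For all other $z$ we have $U_j(p(z))\leq D$. So $L_j(\sigma;\nu)\leq5D\eps$, and \eqref{small} follows from the minimality of $\nu_j$.

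\smallskip

By \eqref{small} and Markov's inequality, the points $z$ with $d(o,z)\geq1$ and $U_j(p(z))\leq20D\eps$ have $\nu_j$-mass at least $3/4-\eps\geq1/2$. Cover $B(o,1)$ by $D$ cells of diameter at most $1/2$. For each $j$ there is then a set $Z_j$ of such points, with $\nu_j(Z_j)\geq1/(2D)$, which $p$ maps into a single cell. There are $D+1$ indices, so two of them, $i<j$, have the same cell. Let $x=p(z)$ for some $z\in Z_j$. Every $w\in Z_i$ satisfies $\beta_w(x)\leq\beta_w(p(w))+1/2=-1/2$. Therefore
\begin{align*}
\Phi_\nu(x)-\Phi_\nu(o)&=\sum_{l=0}^D\theta^l\int\beta_w(x)\,d\nu_l(w)\leq U_j(x)-\frac{\theta^i}{4D}+\sum_{l>i}\theta^l\\
&\leq20D\eps-\frac{\theta^i}{8D}\leq-12D\eps.
\end{align*}
Here we used $\sum_{l>i}\theta^l\leq2\theta^{i+1}=\theta^i/(8D)$ and $\theta^i\geq\theta^D=256D^2\eps$. This contradicts \eqref{balance}.
\end{proof}

\section{Steering a Markov chain}\label{steer}
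In this section we prove Theorems \ref{main} and \ref{charact}. We will build the sets $\Cc_j$ of Proposition \ref{trap} from a reversible chain $(\kappa,\pi)$ on a finite set $A$. We write ${\bb P}^x$ for the law of the chain started at $x$. A path \emph{contains} another one if the latter occurs in it as a block of consecutive terms.

\begin{defi}
A \emph{route} of length $n$ and weight $W\geq1$ is a probability measure $\sigma$ on paths of length $n$ such that $\sigma\leq W\,{\bb P}_n$ and such that the initial point has law $\pi$.
\end{defi}

A route can be prolonged, with the same weight, by running the chain from its last point. The first lemma is a version, for weighted graphs, of the fact that a gap of order $k^{-2}$ places large sets within distance of order $k$ from each other \cite{GM,AM}.

\begin{lemma}\label{reach}
Let $0<\alpha,\delta<1$, let $k\geq2$ be an integer, and assume that the gap is at least $4/(\alpha\delta k^2)$. Let $E$ be a set of paths of length $n$, with $\sigma(E)\geq\alpha$ for some route $\sigma$ of weight $W$. Then there is a route of length $n+k$ and weight $2\alpha^{-1}k^{2k}W$ under which the path contains an element of $E$ with probability at least $1-\delta$.
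\end{lemma}

\begin{proof}
The set $A_0=\{x:\sigma(E\mid y_0=x)\geq\alpha/2\}$ satisfies $\pi(A_0)\geq\alpha/2$, and ${\bb P}^x(E)\geq\alpha/(2W)$ for $x\in A_0$. Define
$$A_{i+1}=A_i\cup\{x:\kappa(x,A_i)\geq k^{-2}\}.$$
By induction, the chain started in $A_i$ visits $A_0$ by time $i$ with probability at least $k^{-2i}$. Let $\varphi(x)$ be the least $i<k$ with $x\in A_i$, and put $\varphi(x)=k$ if there is none. If $\varphi(x)=i\geq2$, then $x\notin A_{i-1}$, so one step from $x$ decreases $\varphi$ by two or more with probability less than $k^{-2}$. By reversibility,
\begin{align*}
\frac12\sum_{x,y}\pi(x)\kappa(x,y)\big(\varphi(x)-\varphi(y)\big)^2&=\sum_{x,y}\pi(x)\kappa(x,y)\big((\varphi(x)-\varphi(y))^+\big)^2\\
&\leq1+k^2\cdot k^{-2}=2.
\end{align*}
On the other hand $\Var_\pi(\varphi)\geq k^2\pi(A_0)\,\pi(\varphi=k)$. The assumption on the gap gives $\pi(\varphi=k)\leq\delta$.

Let $E'$ be the set of paths of length $n+k$ which contain an element of $E$. If $\varphi(x)<k$, the strong Markov property gives ${\bb P}^x(E')\geq k^{-2k}\alpha/(2W)$. To obtain the required route, choose $x$ with law $\pi$ and run the chain from $x$, conditioned on $E'$ if $\varphi(x)<k$ and unconditioned otherwise.
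\end{proof}

We have no control over the last point of a route. To follow several routes in succession we therefore retrace each of them.

\begin{lemma}\label{concat}
Let $0<\delta<1$. Let $\sigma_1,\dots,\sigma_q$ be routes of length $n$ and weight $W$, and let $E_1,\dots,E_q$ be sets of paths with $\sigma_a(E_a)\geq1-\delta$. Then there is a route of length $2qn$ and weight $(W^2/\delta)^q$ under which, with probability at least $1-2q\delta$, the path contains an element of every $E_a$.
\end{lemma}

\begin{proof}
Fix $a$. The route $\sigma=(1-\delta)\sigma_a+\delta\,{\bb P}_n$ has weight $W$, it satisfies $\sigma(E_a)\geq1-2\delta$, and the law $\pi'$ of its last point satisfies $\pi'\geq\delta\pi$. Choose $y$ with law $\pi'$. Then choose $\omega$ and $\omega'$ independently, each with the law $\sigma$ conditioned to end at $y$. Follow $\omega$, and then follow $\omega'$ backwards. The resulting path $\zeta$ occurs with probability
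$$\tau_a(\zeta)=\frac{\sigma(\omega)\sigma(\omega')}{\pi'(y)}\leq\frac{W^2}{\delta}\,\frac{{\bb P}_n(\omega){\bb P}_n(\omega')}{\pi(y)}=\frac{W^2}{\delta}\,{\bb P}_{2n}(\zeta),$$
where the last equality is reversibility. Both $\omega$ and $\omega'$ have law $\sigma$, so both ends of $\zeta$ have law $\pi$.

Now choose $\zeta_1$ with law $\tau_1$, and successively choose $\zeta_a$ with the law $\tau_a$ conditioned to start at the last point of $\zeta_{a-1}$. Each $\zeta_a$ has law $\tau_a$, so it contains an element of $E_a$ with probability at least $1-2\delta$. If $y_1,\dots,y_{q-1}$ are the junction points, the concatenated path has probability
$$\frac{\prod_a\tau_a(\zeta_a)}{\prod_{a<q}\pi(y_a)}\leq\Big(\frac{W^2}{\delta}\Big)^q\,{\bb P}_{2qn}(\zeta_1\cdots\zeta_q),$$
as required.
\end{proof}

We can now prove the general result behind both theorems. It does not require $G$ to be finitely generated.

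\begin{thm}\label{general}
Let $G$ act by isometries on a convex metric space $X$ of bounded geometry. Let $\ell$ be a length function such that $d(x_0,gx_0)\leq L\,\ell(g)$ for some $x_0\in X$, some $L$, and all $g\in G$. If
$$m(R)=\sup_{x\in X}\big|\{g\in B(R):d(x,gx)\leq1\}\big|$$
is bounded by a polynomial in $R$, then $G$ has almost Rapid Decay with respect to $\ell$.
\end{thm}

\begin{proof}
We check the hypothesis of Proposition \ref{crit}. Let $D$, $q$ and $\eps$ be the constants of Proposition \ref{trap}, and put $\alpha=\eps/q$ and $\delta=\eps/(2q)$. Consider a reversible chain on a finite set $A\subseteq B(R)$ with gap at least $4/(\alpha\delta k^2)$, where $k,R\geq2$. Define $n_0=0$, $W_0=1$ and
$$n_j=2q(n_{j-1}+k),\qquad W_j=\big(\delta^{-1}(2\alpha^{-1}k^{2k}W_{j-1})^2\big)^q.$$
There is a constant $b_0$, depending only on $X$, such that $n_D\leq b_0k$ and $W_D/\eps\leq k^{b_0k}$.

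For a path $\omega$, let $H_j(\omega)$ be the set attached by Lemma \ref{hull} to the set of its terms. Put $F=H_D(A)$. Consider all random pairs $(\omega,z)$ such that the law of $\omega$ is a route of length $n_j$ and weight $W_j$, and $z\in H_j(\omega)$. Let $\Cc_j$ be the set of the resulting laws of $z$. It is the image of a compact convex polytope under a linear map. It is nonempty, as one may take the stationary path and $z=y_0x_0$. Since routes can be prolonged, $\Cc_0\subseteq\dots\subseteq\Cc_D$.

Let us verify $(*)$. Let $o\in X$, and let $V_1,\dots,V_q$ be $(j-1)$-large. For each $a$, some route of length $n_{j-1}$ and weight $W_{j-1}$ gives probability at least $\alpha$ to the event that $H_{j-1}(\omega)$ meets $V_a$. By Lemma \ref{hull}(i), this property of $\omega$ is inherited by every path containing $\omega$. Lemmas \ref{reach} and \ref{concat} therefore give a route of length $n_j$ and weight $W_j$ under which $H_{j-1}(\omega)$ meets all the $V_a$ with probability at least $1-2q\delta=1-\eps$. When this happens, pick $z_a\in V_a\cap H_{j-1}(\omega)$ and take $z\in H_j(\omega)$ from Lemma \ref{hull}(iii). Otherwise take $z=y_0x_0$. The law of $z$ is as required in $(*)$.

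Proposition \ref{trap} now provides a ball $O\subseteq X$ of radius $1/\eps$, and a route of length $n_D$ and weight $W_D$, under which $H_D(\omega)$ meets $O$ with probability at least $\eps$. So the set
$$E_0=\{\omega\in A^{n_D+1}:H_D(\omega)\cap O\neq\emptyset\}$$
satisfies ${\bb P}_{n_D}(E_0)\geq\eps/W_D\geq k^{-b_0k}$.

It remains to count, for $\omega\in E_0$, the elements $g$ with $g\omega\in E_0$. Cover $O$ by $\Nc(1/\eps,1)$ sets of diameter at most $1$. Each such $g$ has length at most $2R$, and it sends some $z\in H_D(\omega)$ into one of these sets. If $g$ and $g'$ send the same point $z$ into the same set, then $g^{-1}g'\in B(4R)$ and $d(z,g^{-1}g'z)\leq1$. The number of elements $g$ is thus at most
$$\Nc(1/\eps,1)\,|H_D(\omega)|\,m(4R).$$
The path $\omega$ has at most $b_0k+1$ terms, and $\diam(Ax_0)\leq2LR$. By Lemma \ref{hull}(ii) and the assumption on $m$, the displayed number is at most $(kR)^{b_1}$, where $b_1$ does not depend on $k$, on $R$, or on the chain. The hypothesis of Proposition \ref{crit} holds for any integer $b\geq\max(b_0,b_1,4/(\alpha\delta))$, with $E$ the set of paths of length $bk$ in $A$ which begin with an element of $E_0$.
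\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ act properly and cocompactly by isometries on a proper convex metric space $X$. This covers CAT(0) groups, since a length space with such an action is proper (see \cite{BH}, Chapter I.8). Then $X$ has bounded geometry, and $d(x_0,gx_0)$ is at most a constant times the word length of $g$. If the translates of a compact set $Y$ cover $X$, then every $m(R)$ is bounded by the number of $g$ with $d(Y,gY)\leq1$, which is finite. So Theorem \ref{general} gives \eqref{ARD}, and Proposition \ref{easy} gives \eqref{KS}.
\end{proof}

In Theorem \ref{charact}, an action is called proper if $\{g:d(x,gx)\leq R\}$ is finite for all $x$ and $R$. We need the generalized Margulis lemma.

\begin{thm}[Breuillard, Green and Tao, \cite{BGT} Corollary 11.17]\label{margulis}
For every $K$ there is $\eps_0>0$ with the following property. Let $X$ be a metric space in which every ball of radius $4$ is covered by $K$ balls of radius $1$, and let $G$ be a group of isometries acting properly on $X$. Then for every $x\in X$ the elements $g$ with $d(x,gx)\leq\eps_0$ generate a virtually nilpotent group $G(x)$.
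\end{thm}

The conclusion also holds for a proper action which is not faithful. Its kernel is finite, and a group with a finite normal subgroup and a virtually nilpotent quotient is virtually nilpotent.

\begin{proof}[Proof of Theorem \ref{charact}]
Proposition \ref{easy} gives (a)$\Rightarrow$(b) and (c)$\Rightarrow$(d). The implications (b)$\Rightarrow$(c) and (d)$\Rightarrow$(e) are obvious. Assume (e), and let $x\in X$. Cover $B(x,1)$ by $\Nc(1,\eps_0)$ sets of diameter at most $\eps_0$. If $g,g'\in B(R)$ send $x$ into the same set, then $g^{-1}g'\in G(x)\cap B(2R)$. Hence
$$m(R)\leq\Nc(1,\eps_0)\,\sup_x|G(x)\cap B(2R)|.$$
By Theorem \ref{margulis} and (e), this is bounded by a polynomial, and Theorem \ref{general} gives (a).
\end{proof}

\section{Applications}\label{appl}
We now deduce the two corollaries of the introduction.

\begin{proof}[Proof of Corollary \ref{growth}(a)]
The function $1_A*1_{A'}$ is supported on $AA'$ and its values sum to $|A||A'|$. By the Cauchy-Schwarz inequality and \eqref{KS},
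$$|A|^2|A'|^2\leq|AA'|\,\|1_A*1_{A'}\|_2^2\leq|AA'|\,C_p^2P(r)^2|A|^{2/p}|A'|.$$
It remains to choose $p<2$ with $2/p\leq1+\eps$.
\end{proof}

A probability $G$-space $(\Omega,\nu)$ is \emph{$\mu$-stationary} if $\nu=\sum_g\mu(g)\,g\nu$. Its \emph{Furstenberg entropy} is
$$h_\mu(\nu)=-\sum_g\mu(g)\int\log\frac{dg^{-1}\nu}{d\nu}\,d\nu.$$
The \emph{asymptotic entropy} of $\mu$ is $h(\mu)=\lim H(\mu^{*n})/n$, where $H$ is Shannon's entropy. One always has $h_{\mu^{*n}}(\nu)=n\,h_\mu(\nu)$ and $h_\mu(\nu)\leq h(\mu)$, see \cite{KV}.

\begin{proof}[Proof of Corollary \ref{growth}(b)]
The positive function
$$\varphi(g)=\int\Big(\frac{dg^{-1}\nu}{d\nu}\Big)^{1/2}d\nu$$
is the matrix coefficient of the unit vector $1$ in the Koopman representation. Weak containment gives $|\sum_gf(g)\varphi(g)|\leq\|f\|_*$ for all $f\in{\bb C}G$. By Proposition \ref{easy}(1) and duality, the sum $\Sigma_t=\sum_g\varphi(g)^t(1+\ell(g))^{-st}$ is finite for every $t>2$. By Gibbs' inequality and then Jensen's inequality,
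\begin{align*}
H(\mu^{*n})&\leq\log\Sigma_t-t\sum_g\mu^{*n}(g)\log\frac{\varphi(g)}{(1+\ell(g))^s}\\
&\leq\log\Sigma_t+\frac t2\,n\,h_\mu(\nu)+st\sum_g\mu^{*n}(g)\log(1+\ell(g)).
\end{align*}
The last sum is $o(n)$. Indeed $\log(1+\ell(g_1\cdots g_n))\leq\log n+\max_i\log(1+\ell(g_i))$, and the maximum of $n$ identically distributed nonnegative integrable variables has expectation $o(n)$. Hence $h(\mu)\leq\frac t2h_\mu(\nu)$, and we let $t$ tend to $2$.
\end{proof}

The Baum-Connes conjecture for $G$ asserts that the assembly map $K_*^G(\underline EG)\to K_*(C^*_r(G))$ is an isomorphism. An \emph{unconditional completion} of ${\bb C}G$ is its completion for an algebra norm such that $|f|\leq|f'|$ implies $\|f\|\leq\|f'\|$. Lafforgue's class $\Cc'$ is stable under passing to subgroups. It contains the CAT(0) groups, and the groups acting properly by isometries on the manifolds of Corollary \ref{bc}(a); see \cite{Laf2} and Section 3 of \cite{CR}. We use the following two results.

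\begin{thm}[V.~Lafforgue \cite{Laf2}]\label{laf}
Let $G$ belong to $\Cc'$, and let $\Ac$ be an unconditional completion of ${\bb C}G$. Then the assembly map $K_*^G(\underline EG)\to K_*(\Ac)$ is an isomorphism. If the norm of $\Ac$ dominates $\|\cdot\|_*$, its composition with $K_*(\Ac)\to K_*(C^*_r(G))$ is the Baum-Connes assembly map.
\end{thm}

\begin{thm}[B.~Nica \cite{Nica}]\label{nica}
Let $\iota:\Ac\to\mathcal B$ be a continuous unital morphism of Banach algebras with dense range, and let $\Ac_0$ be a dense subalgebra of $\Ac$. Suppose that $a$ and $\iota(a)$ have the same spectrum for every $n$ and every $a\in M_n(\Ac_0)$. Then $\iota$ induces an isomorphism in $K$-theory.
\end{thm}

\begin{proof}[Proof of Corollary \ref{bc}]
The groups in question belong to $\Cc'$. By Theorems \ref{main} and \ref{charact} they have almost Rapid Decay with respect to some length. Let $\Ac$ be the completion of ${\bb C}G$ for the norm $\|f\|_\Ac=\|\,|f|\,\|_*$. It is unconditional, and its norm dominates $\|\cdot\|_*$. It is enough to check the hypothesis of Theorem \ref{nica} for $\Ac_0={\bb C}G$ and $\mathcal B=C^*_r(G)$.

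Let $a\in M_n({\bb C}G)$ have entries supported in a finite set $S\subseteq B(r)$. The entries of $a^k$ are supported in $S^k\subseteq B(kr)$, and their $\ell^2$ norms are at most $\|a^k\|_*$. Inequality \eqref{ARD} gives $\|a^k\|_{M_n(\Ac)}\leq e^{o(k)}\|a^k\|_*$. So $a$ has the same spectral radius over $\Ac$ and over $C^*_r(G)$.

Suppose now that $a$ is invertible over $C^*_r(G)$. The elements $1-a^*a/\|a\|_*^2$ and $1-aa^*/\|a\|_*^2$ of $M_n({\bb C}G)$ then have spectral radius less than $1$ in both algebras. Hence $a^*a$ and $aa^*$ are invertible over $\Ac$, and so is $a$. Applying this to $a-z$ for $z\in{\bb C}$ shows that the two spectra agree.
\end{proof}

\begin{rem}
The conditions of Theorem \ref{charact} do not follow from properness alone. They fail for $SL_3({\bb Z})$ acting on its symmetric space, because of exponentially distorted unipotent elements. They also fail for the example of S.~Mozes at the end of \cite{CR}, a lattice in a product of two trees whose balls contain finite subgroups of exponential size.
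\end{rem}

\begin{rem}
Taking $h$ proportional to $r$ in \eqref{ARD} gives $\|f\|_*\leq e^{Cr/\log r}\|f\|_2$ for every $f$ supported in the ball $B(r)$ of a CAT(0) group. The gap between this and property RD comes from Lemma \ref{extract}, where the spectral gap is paid for by the term $tNh$. We do not know whether this dependence on the size of the support can be removed.
\end{rem}

\end{document}
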